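\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\whp}{\textbf{whp}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}[1]{\textbf{\emph{#1}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Random Latin square graphs with few generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christofides and Markstr\"om bounded the second eigenvalue of a random Latin square graph on $n$ vertices and deduced that $O(\log n)$ random symbols give an expander. We strengthen their inequality, keeping its exponent and reducing the factor $n$ according to the quasirandomness of the square. For almost every Latin square, $O(\log\log n)$ symbols suffice. The same is true of random Cayley graphs of symmetric groups and of all non-abelian finite simple groups. For an arbitrary group we show that the Alon--Roichman theorem holds with the number of conjugacy classes in place of the order. We also show that $O(\log\log d)$ random elements suffice for one irreducible representation of dimension $d$, which is best possible and answers a question of Lovett, Moore and Russell.
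\end{abstract}
\maketitle

\section{Introduction}

One of the simplest ways to obtain an expander from a group is to choose its generators at random. Alon and Roichman~\cite{AR} proved that $O(\log n)$ generators are enough for every group of order $n$. Christofides and Markstr\"om~\cite{CM} showed that this does not depend on associativity, by extending it to Latin squares. In this paper we show that the number of generators can often be reduced exponentially.

Let us first describe the model. Let $L$ be a \bi{Latin square} of order $n\geq2$, that is, an $n\times n$ array whose rows and columns are permutations of $[n]$. For $s\in[n]$, let $L(s)$ be the permutation matrix marking the cells which contain $s$. Choose $s_1,\dots,s_k\in[n]$ independently and uniformly. The \bi{random Latin square graph} is the $2k$-regular multigraph with adjacency matrix $\sum_i(L(s_i)+L(s_i)^T)$. As in~\cite{CM}, this model is denoted by $\mathscr G_{\mathrm m}(L,k)$. By a \bi{table} of a group $\Gamma$ we mean any square obtained from $L_{xy}=xy^{-1}$ by permuting rows, columns and symbols. Group tables give both random Cayley graphs and random Cayley sum graphs.

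The Alon--Roichman theorem has been sharpened several times. Landau and Russell~\cite{LR}, Loh and Schulman~\cite{LS}, and Christofides and Markstr\"om~\cite{CM08} replaced $n$ by the sum of the dimensions of the irreducible representations. This sum is at least $\sqrt n$, so the gain in $k$ is a constant factor. Brailovskaya and van Handel~\cite{BvH} obtained sharp eigenvalue bounds for groups without small representations, but with $k$ larger than a power of $\log n$. For simple groups of Lie type of bounded rank, two random generators give an expander, by Bourgain and Gamburd~\cite{BG} and Breuillard, Green, Guralnick and Tao~\cite{BGGT}. For the symmetric group $S_N$, Kassabov~\cite{Kas} constructed bounded expanding generating sets, and Cassidy~\cite{Cas} proved that boundedly many random permutations expand in the action on $N^\alpha$-tuples, for small $\alpha>0$. For random Cayley graphs of $S_N$ itself, or of classical groups of unbounded rank, we know of no earlier bound of smaller order than $\log n$.

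Our results are stated and compared with earlier ones in Section~\ref{S:results}. They rest on an operator inequality proved in Section~\ref{S:operator}, and are deduced from it in Sections~\ref{S:expansion} and~\ref{S:simple}. Section~\ref{S:final} lists some remaining questions.

\section{Statement and discussion of results}\label{S:results}

Logarithms without a base are natural, and \whp\ means with probability tending to $1$ as $n\to\infty$. Let $V_0\subseteq\mathbb C^n$ be the space of vectors with coordinate sum zero. For $G\in\mathscr G_{\mathrm m}(L,k)$, the \bi{second eigenvalue} $\mu(G)$ is the norm on $V_0$ of the adjacency matrix divided by $2k$. For $0<\eps<1$ and an integer $t\geq0$ we put
\[
H_\eps=\frac{1+\eps}{2}\log(1+\eps)+\frac{1-\eps}{2}\log(1-\eps),\qquad
B_t(k,\eps)=\sum_{j=0}^t\binom kj\eps^j .
\]
Thus $H_\eps$ is the quantity $H(\frac{1+\eps}2)$ of~\cite{CM}, and $\eps^2/2\leq H_\eps\leq\eps$.

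\subsection{Latin squares}

The main theorem of~\cite{CM} is the inequality
\begin{equation}\label{old}
\Pr(\mu(G)\geq\eps)\leq 2n\,e^{-kH_\eps}.
\end{equation}
Some dependence on $L$ is needed to reduce the order of $k$, since $\mathbb Z_2^r$ cannot be generated by fewer than $r$ elements. We define the \bi{quasirandomness} $m(L)$ by
\[
\frac1{m(L)}=\max\Big\{\frac1n\sum_{s=1}^n|\langle u,L(s)v\rangle|^2:\ u,v\in V_0,\ \|u\|=\|v\|=1\Big\}.
\]
Clearly $m(L)\geq1$, and averaging $u$ over an orthonormal basis gives $m(L)\leq n-1$. For a group table, $m(L)$ is the least dimension of a non-trivial irreducible representation, the parameter studied by Gowers~\cite{Gow}. Here is our main result.

\begin{theorem}[Second eigenvalue]\label{main}
Let $L$ be a Latin square of order $n$ and let $G\in\mathscr G_{\mathrm m}(L,k)$. For every $0<\eps<1$ and every integer $t\geq0$,
\[
\Pr(\mu(G)\geq\eps)\leq\frac{2n}{m(L)^{1-2^{-t}}}\,B_t(k,\eps)\,e^{-kH_\eps}.
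\]
\end{theorem}

The case $t=0$ is exactly~\eqref{old}. When $t$ is about $\log_2\log_2n$, we save essentially the whole factor $m(L)$ at the cost of a polynomial of degree $t$ in $k$.

\begin{corollary}[Expansion]\label{expansion}
For $0<\eps<1$ and $\delta>0$ there is a $C$ such that the following holds. If $L_n$ is a Latin square of order $n$ and
\[
k\geq\frac{1+\delta}{H_\eps}\log\frac n{m(L_n)}+C\log\log n,
\]
then $G\in\mathscr G_{\mathrm m}(L_n,k)$ satisfies $\mu(G)<\eps$ \whp.
\end{corollary}

For a typical Latin square both terms are doubly logarithmic.

\begin{theorem}[Almost all Latin squares]\label{typical}
There is a $c>0$ such that a proportion $1-o(1)$ of the Latin squares of order $n$ have $m(L)\geq cn/(\log n)^7$. For these squares, $\mu(G)<\eps$ \whp\ whenever $k\geq C(\eps)\log\log n$.
\end{theorem}

\subsection{Groups}

All our representations are complex and unitary. We write $d_\rho$ and $\chi_\rho$ for the dimension and character of $\rho$, and $\cl(\Gamma)$ for the number of conjugacy classes of $\Gamma$. Given independent uniform elements $g_1,g_2,\dots$ of $\Gamma$, let
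\[
M_k(\rho)=\rho(g_1)+\dots+\rho(g_k).
\]

Wigderson asked whether a bounded $k$ makes the expectation of $\|M_k(\rho)\|/k$ bounded away from $1$ for every non-trivial irreducible $\rho$. Lovett, Moore and Russell~\cite{LMR} showed that it does not. For instance, $\Gamma=S_3^r$ has an irreducible representation of dimension $2^r$ with $\|M_k(\rho)\|=k$ \whp\ for $k\leq c\log r$. They left open the problem of closing the gap between their lower bound $\Omega(\log\log|\Gamma|)$ and the upper bound $O(\log|\Gamma|)$. We show that their lower bound is the truth.

\begin{theorem}[One representation]\label{one}
Let $\rho$ be a non-trivial irreducible representation of a finite group, of dimension $d$. For every $0<\eps<1$ and every integer $t\geq0$,
\[
\Pr(\|M_k(\rho)\|\geq\eps k)\leq2d^{2^{-t}}B_t(k,\eps)\,e^{-kH_\eps}.
\]
In particular, this probability is at most $4(4/\eps)^{\lceil\log_2\log_2(2d)\rceil}e^{-k\eps^2/4}$.
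\end{theorem}

It is noted in~\cite{LMR} that a positive answer to Wigderson's question would have implied that $O(\log\cl(\Gamma))$ random elements always give an expander. This consequence turns out to be true nevertheless.

\begin{corollary}[Cayley graphs]\label{cayley}
Let $L$ be a table of a group $\Gamma$ of order $n$ and let $G\in\mathscr G_{\mathrm m}(L,k)$. For every $0<\eps<1$ and every integer $t\geq0$,
\[
\Pr(\mu(G)\geq\eps)\leq2\Big(\sum_{\rho\neq1}d_\rho^{2^{-t}}\Big)B_t(k,\eps)\,e^{-kH_\eps},
\]
where $\rho$ runs over the non-trivial irreducible representations. Moreover, $\mu(G)<\eps$ \whp\ whenever $k\geq C(\eps)\log\cl(\Gamma)$.
\end{corollary}

Here $t=0$ is the bound of~\cite{CM08}. For $S_N$ the corollary lowers the number of generators from $O(N\log N)$ to $O(\sqrt N)$. With the help of known character estimates, our method reaches $O(\log N)$.

\begin{theorem}[Symmetric and simple groups]\label{simple}
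For every $0<\eps<1$ there is a $C$ such that the following holds. Let $L$ be a table of a symmetric group or a non-abelian simple group of order $n$, and let $k\geq C\log\log n$. Then $G\in\mathscr G_{\mathrm m}(L,k)$ satisfies $\mu(G)<\eps$ \whp.
\end{theorem}

In view of~\cite{BGGT}, the interest of this theorem lies in the groups of unbounded degree or rank.

Finally, the work of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}, combined with~\eqref{old}, shows that $O(\log n)$ random symbols give a Hamiltonian graph. Our bounds carry over to this property.

\begin{corollary}[Hamiltonicity]\label{ham}
There is an absolute constant $\eps>0$ such that $G$ is \whp\ Hamiltonian under the conditions on $L$ and $k$ given, for this $\eps$, in any of Corollary~\ref{expansion}, Theorem~\ref{typical}, Corollary~\ref{cayley} and Theorem~\ref{simple}.
\end{corollary}

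\section{An operator inequality}\label{S:operator}

The proof of~\eqref{old} follows the method of Ahlswede and Winter~\cite{AW}. It bounds the largest eigenvalue of $e^{\theta X}$ by the trace, and so loses a factor equal to the dimension. We pass from the trace to the largest eigenvalue in stages, following the average of the $r$ largest eigenvalues for several values of $r$ at once. At each stage the ratio $r/m$ is squared, so about $\log_2\log_2m$ stages are needed. The scheme resembles the layered induction of Azar, Broder, Karlin and Upfal~\cite{ABKU} for balanced allocations.

\begin{theorem}[Operator Hoeffding inequality with weak variance]\label{operator}
Let $Y_1,\dots,Y_k$ be self-adjoint operators on a Hilbert space of dimension $d$, forming a martingale difference sequence for a filtration $(\mathscr F_i)$, and let $1\leq m\leq d$. Suppose that $\|Y_i\|\leq1$ and that
\begin{equation}\label{weak}
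\E\big(|\langle u,Y_iv\rangle|^2\mid\mathscr F_{i-1}\big)\leq1/m\quad\text{for all unit vectors }u,v.
\end{equation}
Then, for every $0<\eps<1$ and every integer $t\geq0$,
\[
\Pr\big(\lambda_{\max}(Y_1+\dots+Y_k)\geq\eps k\big)\leq\frac d{m^{1-2^{-t}}}\,B_t(k,\eps)\,e^{-kH_\eps}.
\]
\end{theorem}

We need some notation for the proof. For self-adjoint $Z$, let $Z_+$ be its positive part, $\|Z\|_2$ its Hilbert--Schmidt norm, and $z_1\geq\dots\geq z_d$ its eigenvalues. For real $1\leq r\leq d$ define the \bi{Ky Fan average}
\[
K_r(Z)=\frac{z_1+\dots+z_{\lfloor r\rfloor}+(r-\lfloor r\rfloor)z_{\lceil r\rceil}}r .
\]
By Ky Fan's principle, $K_r(Z)$ is the maximum of $\tr(QZ)$ over all $Q$ with $0\leq Q\leq I/r$ and $\tr Q=1$. Hence $K_r$ is monotone, subadditive and positively homogeneous. Every such $Q$ has $\tr Q^2\leq1/r$, so
\begin{equation}\label{HS}
K_r(Z)\leq r^{-1/2}\|Z\|_2 .
\end{equation}
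The definition also gives, for every real $b$,
\begin{equation}\label{cut}
K_r(Z)\leq b+\frac{\tr(Z-bI)_+}r,\quad\text{with equality when }b=z_{\lceil r\rceil}.
\end{equation}
Finally, we use the majorisation form of the Golden--Thompson inequality (see~\cite{Tho} or~\cite[Chapter IX]{Bha}): for self-adjoint $X$ and $Y$,
\begin{equation}\label{GT}
K_r(e^{X+Y})\leq K_r(e^{X/2}e^Ye^{X/2}).
\end{equation}
This is usually stated for integer $r$, and extends to real $r$ because $rK_r$ is affine in $r$ between consecutive integers.

The following deterministic lemma is the main step.

\begin{lemma}\label{step}
Let $X,Y$ be self-adjoint with $\|Y\|\leq1$, let $\theta>0$ and let $1\leq r\leq s\leq d$. Put $\tau=\tanh\theta$, $Z=e^{\theta X}$, $b=z_{\lceil s\rceil}$ and $W=(Z-bI)_+$. Then
\[
\frac{K_r(e^{\theta(X+Y)})}{\cosh\theta}\leq K_r(Z)+\tau K_s(Z)+\tau\Big(\frac{\|W^{1/2}YW^{1/2}\|_2}{\sqrt r}-\frac{\tr W}s\Big).
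\]
\end{lemma}

\begin{proof}
Let $P=I+\tau Y$, so that $0\leq P\leq(1+\tau)I$. Convexity of $y\mapsto e^{\theta y}$ on $[-1,1]$ gives $e^{\theta Y}\leq(\cosh\theta)P$. By~\eqref{GT}, the left-hand side is therefore at most $K_r(Z^{1/2}PZ^{1/2})$.

For positive semidefinite $A$, the operators $A^{1/2}PA^{1/2}$ and $P^{1/2}AP^{1/2}$ have the same eigenvalues. Since $Z\leq W+bI$ and $b>0$, we get
\begin{align*}
K_r(Z^{1/2}PZ^{1/2})&=K_r(P^{1/2}ZP^{1/2})\\
&\leq K_r(P^{1/2}WP^{1/2})+(1+\tau)b\\
&=K_r(W+\tau W^{1/2}YW^{1/2})+(1+\tau)b\\
&\leq K_r(W)+b+\tau b+\tau r^{-1/2}\|W^{1/2}YW^{1/2}\|_2,
\end{align*}
using~\eqref{HS} in the last line. As $r\leq s$, the $\lceil r\rceil$ largest eigenvalues of $Z$ are at least $b$, so $K_r(W)+b=K_r(Z)$. In the term $\tau b$ we substitute $b=K_s(Z)-\tr W/s$, which is the equality case of~\eqref{cut}.
\end{proof}

Note that $W$ does not depend on $Y$. Let $(e_a)$ be an orthonormal eigenbasis of $W$, with eigenvalues $w_a\geq0$. If $Y$ is random and $\E|\langle u,Yv\rangle|^2\leq1/m$ for all unit $u,v$, then
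\begin{equation}\label{second}
\E\|W^{1/2}YW^{1/2}\|_2^2=\sum_{a,a'}w_aw_{a'}\,\E|\langle e_a,Ye_{a'}\rangle|^2\leq\frac{(\tr W)^2}m .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{operator}]
Choose $\theta$ with $\tanh\theta=\eps$, so that $\theta\eps-\log\cosh\theta=H_\eps$. Let $X_i=Y_1+\dots+Y_i$. For $0\leq j\leq t$ put
\[
r_j=m^{1-2^{-j}},\qquad a_j(i)=\frac{\E K_{r_j}(e^{\theta X_i})}{(\cosh\theta)^i},\qquad D=\frac d{r_t}.
\]
Then $1=r_0\leq\dots\leq r_t\leq d$ and $r_{j+1}^2=mr_j$. Also $a_j(0)=1\leq D$.

By~\eqref{GT} with $r=d$, we have $\tr e^{\theta X_i}\leq\cosh\theta\,\tr\big(e^{\theta X_{i-1}}(I+\eps Y_i)\big)$. Since $\E(Y_i\mid\mathscr F_{i-1})=0$, it follows that $\E\tr e^{\theta X_i}\leq d(\cosh\theta)^i$. Taking $b=0$ in~\eqref{cut} gives $a_t(i)\leq D$ for all $i$.

Now let $j<t$ and apply Lemma~\ref{step} to $X_{i-1}$ and $Y_i$, with $r=r_j$ and $s=r_{j+1}$. By~\eqref{second} and Cauchy--Schwarz,
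\[
\E\Big(\frac{\|W^{1/2}Y_iW^{1/2}\|_2}{\sqrt{r_j}}\ \Big|\ \mathscr F_{i-1}\Big)\leq\frac{\tr W}{\sqrt{mr_j}}=\frac{\tr W}{r_{j+1}} .
\]
So the last term in the lemma has non-positive expectation, and
\[
a_j(i)\leq a_j(i-1)+\eps\,a_{j+1}(i-1).
\]
Pascal's rule gives $B_u(i,\eps)=B_u(i-1,\eps)+\eps B_{u-1}(i-1,\eps)$ for $u\geq1$. By induction on $i$ we obtain $a_j(i)\leq DB_{t-j}(i,\eps)$ for all $j$. Since $K_1(e^{\theta X_k})=e^{\theta\lambda_{\max}(X_k)}$, Markov's inequality yields
\[
\Pr(\lambda_{\max}(X_k)\geq\eps k)\leq e^{-\theta\eps k}(\cosh\theta)^ka_0(k)\leq DB_t(k,\eps)e^{-kH_\eps}.\qedhere
\]
\end{proof}

To estimate $B_t$, observe that $\eps^j\leq(\eps/x)^tx^j$ whenever $0<x\leq\eps$ and $j\leq t$. Hence
\begin{equation}\label{B}
B_t(k,\eps)\leq(\eps/x)^te^{kx}\qquad(0<x\leq\eps).
\end{equation}
We will apply the theorem in the following form.

\begin{lemma}\label{nonsa}
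Let $U_1,\dots,U_k$ be independent random operators on a Hilbert space of dimension $d$, and let $1\leq m\leq d$. Suppose that $\|U_i\|\leq1$, $\E U_i=0$ and $\E|\langle u,U_iv\rangle|^2\leq1/m$ for all unit $u,v$. Then, for $0<\eps<1$ and every integer $t\geq0$,
\[
\Pr\Big(\Big\|\sum_iU_i\Big\|\geq\eps k\Big)\leq\frac{2d}{m^{1-2^{-t}}}B_t(k,\eps)e^{-kH_\eps}.
\]
In particular, this probability is at most $(4d/m)(4/\eps)^{\lceil\log_2\log_2(2m)\rceil}e^{-k\eps^2/4}$.
\end{lemma}

\begin{proof}
Let $Y_i=\left(\begin{smallmatrix}0&U_i\\U_i^*&0\end{smallmatrix}\right)$ be the usual \bi{dilation} of $U_i$. The eigenvalues of $\sum Y_i$ are the singular values of $\sum U_i$ and their negatives. For unit vectors $u=(u_1,u_2)$ and $v=(v_1,v_2)$, the triangle inequality in $L^2$ gives
\[
\big(\E|\langle u,Y_iv\rangle|^2\big)^{1/2}\leq m^{-1/2}\big(\|u_1\|\|v_2\|+\|u_2\|\|v_1\|\big)\leq m^{-1/2}.
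\]
So Theorem~\ref{operator} applies in dimension $2d$. For the last assertion take $t=\lceil\log_2\log_2(2m)\rceil$, so that $m^{2^{-t}}\leq2$, and use~\eqref{B} with $x=\eps^2/4$.
\end{proof}

\section{Expansion and its consequences}\label{S:expansion}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $U_i$ be the restriction of $L(s_i)$ to $V_0$. It is unitary, and $\E U_i=0$ because $\sum_sL(s)$ is the all-ones matrix. Also
\begin{equation}\label{mu}
\mu(G)=\frac1{2k}\Big\|\sum_i(U_i+U_i^*)\Big\|\leq\frac1k\Big\|\sum_iU_i\Big\| .
\end{equation}
Now apply Lemma~\ref{nonsa} with $d=n-1$ and $m=m(L)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{expansion}]
Take $t=\lceil\log_2\log_2(2n)\rceil$, which is at most $2\log\log n$ for large $n$, and take $x=\delta H_\eps/(1+\delta)$ in~\eqref{B}. Theorem~\ref{main} gives
\[
\Pr(\mu(G)\geq\eps)\leq\frac{4n}{m(L_n)}(\eps/x)^te^{-kH_\eps/(1+\delta)}\leq4(\log n)^{2\log(\eps/x)-CH_\eps/(1+\delta)}.
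\]
This tends to $0$ if $C$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
By Schur's orthogonality relations, $\E\rho(g_i)=0$ and $\E|\langle u,\rho(g_i)v\rangle|^2=1/d$ for unit $u,v$. Apply Lemma~\ref{nonsa} with $m=d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cayley}]
For $L_{xy}=xy^{-1}$, the map $s\mapsto L(s)$ is the left regular representation. Permuting rows and columns multiplies every $L(s)$ on the left and right by fixed permutation matrices, which does not change the right-hand side of~\eqref{mu}. Permuting symbols does not change its distribution. So for every table of $\Gamma$ we may write
\begin{equation}\label{sigma}
\mu(G)\leq\sigma_k:=\max_{\rho\neq1}\|M_k(\rho)\|/k .
\end{equation}
The inequality follows from Theorem~\ref{one} and the union bound. In the same way, for large $n$,
\[
\Pr(\mu(G)\geq\eps)\leq4\cl(\Gamma)(4/\eps)^{2\log\log n}e^{-k\eps^2/4}.
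\]
Pyber~\cite{Pyb} proved that $\cl(\Gamma)\geq c\log n/(\log\log n)^8$ for large $n$, with $c>0$ absolute. Hence $\log\log n=O(\log\cl(\Gamma))$, and the second assertion follows.
\end{proof}

We turn to typical Latin squares. For sets $A,B,C\subseteq[n]$ of sizes $a,b,c$, let $e(A,B,C)$ be the number of cells in $A\times B$ whose symbol lies in $C$. We use two results on a uniformly random Latin square. Kwan and Sudakov~\cite{KS} proved that \whp, for all $A,B,C$,
\begin{equation}\label{KS}
|e(A,B,C)-abc/n|=O\big(\sqrt{abc}\,\log n+n(\log n)^2\big).
\end{equation}
For small sets we use the following special case of the main theorem of Allsop and Morris~\cite{AM}. There are constants $0<\alpha<1$ and $\Delta$ such that, for large $n$, a partial Latin square with $u$ entries which occupies at most $\alpha n$ rows, $\alpha n$ columns and $\alpha n$ symbols is contained in the random square with probability at most $(\Delta/n)^u$.

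\begin{proof}[Proof of Theorem~\ref{typical}]
We claim that \whp, for all non-empty $A,B,C$,
\begin{equation}\label{disc}
|e(A,B,C)-abc/n|=O\big((\log n)^2\sqrt{abc}\big).
\end{equation}
For $abc\geq n^2$ this follows from~\eqref{KS}. Suppose that $abc<n^2$. Then $abc/n\leq\sqrt{abc}$, so only an upper bound on $e(A,B,C)$ is needed. By the symmetry between rows, columns and symbols we may assume that $a\leq b\leq c$.

If $ab\leq c/\alpha^2$, then $e(A,B,C)\leq ab\leq\sqrt{abc}/\alpha$. Otherwise $c<\alpha\sqrt{abc}<\alpha n$. In this case let $u=\lceil(\log n)^2\sqrt{abc}\rceil$. For large $n$,
\[
\Pr(e(A,B,C)\geq u)\leq\binom{abc}u\Big(\frac\Delta n\Big)^u\leq\Big(\frac{e\Delta abc}{nu}\Big)^u\leq e^{-u}\leq e^{-c(\log n)^2}.
\]
There are at most $n^{3c}$ triples for each $c$, so the union bound proves the claim.

Next we pass from sets to vectors. A vector with $v_1\geq\dots\geq v_n\geq v_{n+1}=0$ equals $\sum_i(v_i-v_{i+1})\mathbf 1_{[i]}$, and
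\[
\sum_i(v_i-v_{i+1})\sqrt i=\sum_iv_i(\sqrt i-\sqrt{i-1})\leq\|v\|\sqrt{1+\log n}.
\]
By splitting real and imaginary parts into positive and negative parts, we can therefore write any $v\in\mathbb C^n$ as $\sum_A\beta_A\mathbf 1_A$ with $\sum_A|\beta_A|\sqrt{|A|}\leq2\|v\|\sqrt{1+\log n}$. So~\eqref{disc} implies that, for all unit vectors $u,v,w$,
\[
\Big|\sum_{x,y,s}\Big(L(s)_{xy}-\frac1n\Big)\bar u_xv_yw_s\Big|=O\big((\log n)^{7/2}\big).
\]
Taking $u,v\in V_0$ and maximising over $w$ gives $\sum_s|\langle u,L(s)v\rangle|^2=O((\log n)^7)$. Thus $n/m(L)=O((\log n)^7)$, and Corollary~\ref{expansion} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ham}]
By~\cite{DMMPS} there is a constant $D\geq2$ such that a graph on $n\geq3$ vertices is Hamiltonian provided that every set $A$ with $|A|<n/(2D)$ has at least $D|A|$ outside neighbours, and any two disjoint sets of size at least $n/(2D)$ are joined by an edge.

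Suppose that $\mu(G)<\eps=1/(4D)$. Counting edges with multiplicity, the expander mixing lemma gives
\[
\Big|\frac{e(A,B)}{2k}-\frac{|A||B|}n\Big|\leq\eps\sqrt{|A||B|}.
\]
The second condition follows at once. If $A$ violates the first, let $B=A\cup N(A)$. Then $e(A,B)=2k|A|$ and $|B|<(D+1)|A|<3n/4$, so $1<3/4+\eps\sqrt{D+1}$. This is a contradiction.
\end{proof}

\section{Symmetric and simple groups}\label{S:simple}

The groups of Theorem~\ref{simple} have too many representations for the union bound used above. We will apply that bound only to a small family of them. By comparing characters, we then show that every other representation has only a tiny proportion of large singular values. Starting from this proportion, Lemma~\ref{step} removes the remaining large singular values, with a failure probability small enough to be summed.

Let $\Gamma$ have order $n$, put $\ell=\log\log n$, and let $0<a\leq1$. We call $\Gamma$ \bi{$a$-controlled} if there is a set $R$ of at most $(\log n)^{1/a}$ non-trivial irreducible representations with the following property. To each non-trivial irreducible $\rho\notin R$ one can assign a number $\gamma_\rho>0$ and a transitive $\Gamma$-set $\Omega_\rho$ so that:
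\begin{enumerate}
\item[(i)] $|\Omega_\rho|\geq1/\gamma_\rho$, and all non-trivial constituents of the permutation representation on $\Omega_\rho$ lie in $R$;
\item[(ii)] $|\chi_\rho(g)|/d_\rho\leq f_\rho(g)^a+\gamma_\rho$ for all $g$, where $f_\rho(g)$ is the proportion of points of $\Omega_\rho$ fixed by $g$;
\item[(iii)] $\gamma_\rho\leq e^{-a\ell^2}$ for each $\rho$, and $\sum_\rho\gamma_\rho^{1/a}\leq1$.
\end{enumerate}
All these requirements become weaker as $a$ decreases. Recall that $\sigma_k$ was defined in~\eqref{sigma}.

\begin{lemma}\label{transfer}
For $0<a\leq1$ and $0<\eps<1$ there is a $C$ such that, if $\Gamma$ is $a$-controlled and $k\geq C\ell$, then $\sigma_k\leq2\eps$ \whp.
\end{lemma}

\begin{proof}
Put $\theta=\eps/4$, $\tau=\tanh\theta$ and $\kappa=\theta^{2/a}$. We take $C$ large in terms of $a$ and $\eps$, and then $n$ large. We first show that $\sigma_k\leq\eps$ \whp, uniformly for $C\ell\leq k\leq3C\ell$.

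\medskip\noindent\emph{The representations in $R$.}
Let $\mathcal E$ be the event that $\|M_i(\pi)\|\leq\kappa k$ for all $\pi\in R$ and $i\leq k$. Apply Lemma~\ref{nonsa} with $m=d_\pi$ to $\pi(g_1),\dots,\pi(g_i),0,\dots,0$. It shows that $\mathcal E$ fails with probability at most
\[
4k\,e^{\ell/a}(4/\kappa)^{2\ell}e^{-k\kappa^2/4}=o(1).
\]

\medskip\noindent\emph{Most singular values of the other representations.}
Fix a non-trivial irreducible $\rho\notin R$, and drop the subscript $\rho$ from $d,\gamma,\Omega$ and $f$. We claim that on $\mathcal E$, for each $1\leq i\leq k$,
\begin{equation}\label{bulk}
\text{at most }3\theta^{-2}\gamma^{a/2}d\text{ singular values of }M_i(\rho)\text{ exceed }\theta k.
\end{equation}
Let $p$ be the largest integer with $\theta^{4p}\geq\gamma^a$. By (iii), $p\geq1$. With $g_1,\dots,g_k$ fixed, let $w=g_{j_1}g_{j_2}^{-1}\cdots g_{j_{2p-1}}g_{j_{2p}}^{-1}$, where the indices are independent and uniform in $[i]$. For every representation $\pi$,
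\[
\tr\big((M_i(\pi)M_i(\pi)^*)^p\big)=i^{2p}\,\E_w\chi_\pi(w).
\]
Let $\beta=(i/k)^{2p}\leq1$. The permutation representation on $\Omega$ contains the trivial representation once, so (i) and $\mathcal E$ give $\beta\,\E_wf(w)\leq\gamma+\kappa^{2p}$. By (ii) and Jensen's inequality,
\[
\frac{\tr\big((M_i(\rho)M_i(\rho)^*)^p\big)}{d\,k^{2p}}\leq\big(\beta\,\E_wf(w)\big)^a+\gamma\leq2\gamma^a+\theta^{4p}\leq3\theta^{4p}.
\]
So at most $3\theta^{2p}d$ singular values exceed $\theta k$. Since $\theta^{4p+4}<\gamma^a$, this proves~\eqref{bulk}.

\medskip\noindent\emph{Bad times.}
In this step we do not condition on $\mathcal E$. Let $Y_i$ be the dilation of $\rho(g_i)$, let $X_i=Y_1+\dots+Y_i$ and let $Z_i=e^{\theta X_i}$. Put
\[
\delta=\gamma^{a/4},\qquad t=\lceil3\ell\rceil,\qquad r_j=\max\{1,\delta^{(3/2)^j}d\}\quad(0\leq j\leq t).
\]
This time the $r_j$ are non-increasing. We have $r_t=1$, because $\delta\leq1/e$ and $(3/2)^t\geq\log n$.

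For $1\leq j\leq t$, apply Lemma~\ref{step} to $X_{i-1}$ and $Y_i$ with $r=r_j$ and $s=r_{j-1}$. Call the time $i$ \emph{bad} for $\rho$ if the last term of that lemma is positive for some $j$. If $r_{j-1}=1$, then $W=0$ and the term vanishes. Otherwise, by~\eqref{second} with $m=d$ and Markov's inequality, the probability that it is positive, given $g_1,\dots,g_{i-1}$, is at most $r_{j-1}^2/(dr_j)\leq\delta^{1/2}$.

Let $T=\lceil32/a^2\rceil$. As $kt=O(\ell^2)$, condition (iii) gives $kt\leq\gamma^{-a/16}$. So the probability that $\rho$ has at least $T$ bad times is at most
\[
(kt\delta^{1/2})^T\leq\gamma^{aT/16}\leq\gamma^{2/a}.
\]
By (iii), these bounds sum to $o(1)$. Hence \whp\ $\mathcal E$ holds and every $\rho$ has fewer than $T$ bad times. We assume this from now on.

\medskip\noindent\emph{The largest singular value.}
We have $\|X_i\|\leq k$ and $r_0\geq\delta d$. So~\eqref{bulk}, and~\eqref{cut} with $b=e^{\theta^2k}$, give for all $i\leq k$
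\begin{equation}\label{base}
K_{r_0}(Z_i)\leq e^{\theta^2k}+3\theta^{-2}\gamma^{a/4}e^{\theta k}\leq2e^{\theta^2k}.
\end{equation}
The last inequality uses (iii) and $k\leq3C\ell$. Let $\Psi_i=\max_{0\leq j\leq t}\tau^jK_{r_j}(Z_i)$, so that $\Psi_0=1$. If $i$ is not bad, then Lemma~\ref{step} gives, for $j\geq1$,
\[
\tau^jK_{r_j}(Z_i)\leq(\cosh\theta)(1+\tau^2)\Psi_{i-1}\leq e^{2\theta^2}\Psi_{i-1}.
\]
If $i$ is bad, then $X_i\leq X_{i-1}+I$ and Weyl's inequality give $\Psi_i\leq e^\theta\Psi_{i-1}$. Using~\eqref{base} for $j=0$, we conclude by induction that $\Psi_k\leq2e^{3\theta^2k+\theta T}$. Since $e^{\theta\|M_k(\rho)\|}=K_1(Z_k)\leq\tau^{-t}\Psi_k$, we obtain
\[
\|M_k(\rho)\|\leq3\theta k+T+\frac{\log2+t\log(1/\tau)}\theta\leq\eps k
\]
for $C$ large. As $\kappa\leq\eps$, this proves that $\sigma_k\leq\eps$ \whp.

\medskip
Finally, for any $k\geq C\ell$, split $g_1,\dots,g_k$ into blocks with lengths in $[C\ell,3C\ell]$. Then $\sigma_k$ is at most a weighted average of the corresponding quantities for the blocks. Each of these is at most $1$, and is \whp\ at most $\eps$. So $\E(\sigma_k-\eps)_+=o(1)$, and Markov's inequality finishes the proof.
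\end{proof}

\begin{lemma}\label{sym}
There is an $a>0$ such that $S_N$ is $a$-controlled for all large $N$.
\end{lemma}

\begin{proof}
Index the irreducible representations by partitions $\nu$ of $N$. Let $h=h(\nu)=N-\max\{\nu_1,\nu_1'\}$, where $\nu'$ is the conjugate partition. An integer $h$ has at most $e^{3\sqrt h}$ partitions, so each value of $h(\nu)$ is taken at most $2e^{3\sqrt h}$ times.

Roichman~\cite{Roi} proved that there are constants $b>0$ and $0<q<1$ such that, if $N>4$ and $g$ moves $x$ points, then $|\chi_\nu(g)|/d_\nu\leq\max\{\nu_1/N,\nu_1'/N,q\}^{bx}$. Hence, for an absolute $0<c\leq1$,
\begin{equation}\label{roi}
|\chi_\nu(g)|/d_\nu\leq e^{-chx/N}.
\end{equation}

Let $R$ consist of the non-trivial representations with $h\leq(\log N)^2$ together with those having two rows. Then $|R|\leq N^4\leq(\log n)^4$ for large $N$. For any other non-trivial $\nu$, let $\gamma_\nu=e^{-ch/4}$, and let $\Omega_\nu$ be the family of $u$-subsets of $[N]$, where $u=\lfloor h/2\rfloor\leq N/2$. Its constituents have at most two rows, and $|\Omega_\nu|\geq2^u\geq e^{h/4}$. This gives (i). Condition (iii) holds for small $a$, because $\ell\leq2\log N$ and $\sum_{h>(\log N)^2}2e^{3\sqrt h-ch/4}=o(1)$.

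For (ii), if $x>N/4$ then~\eqref{roi} is at most $\gamma_\nu$. If $x\leq N/4$, then counting the subsets which consist of fixed points gives
\[
f_\nu(g)\geq\prod_{i=0}^{u-1}\Big(1-\frac x{N-i}\Big)\geq\Big(1-\frac{2x}N\Big)^u\geq e^{-2hx/N}.
\]
So~\eqref{roi} is at most $f_\nu(g)^{c/2}$.
\end{proof}

For a finite simple group $\Gamma$ of Lie type over $\mathbb F_q$, of untwisted rank $r$, we use the following facts. The positive constants $c_0$ and $C_0$ are absolute.
\begin{enumerate}
\item[(a)] $|\Gamma|\leq q^{C_0r^2}$; $\cl(\Gamma)\leq q^{C_0r}$ (Liebeck and Pyber~\cite{LP}); and $d_\rho\geq q^{c_0r}$ for every non-trivial irreducible $\rho$ (Landazuri and Seitz~\cite{LaS}).
\item[(b)] For irreducible $\rho$ we have $|\chi_\rho(g)|/d_\rho\leq d_\rho^{-c_0\log|g^\Gamma|/\log|\Gamma|}$, where $g^\Gamma$ is the conjugacy class of $g$. This is the main theorem of Larsen and Tiep~\cite{LT}.
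\item[(c)] Suppose that $\Gamma$ is classical, with natural module of large dimension $N$. Let $x$ be the codimension of a largest eigenspace, over the algebraic closure, of a lift of $g$ to this module. Then $|\chi_\rho(g)|/d_\rho\leq d_\rho^{-c_0x/N}$ for irreducible $\rho$~\cite[Theorem 5.5]{LT}.
\end{enumerate}

\begin{lemma}\label{lie}
There is an $a>0$ such that every sufficiently large finite simple group of Lie type is $a$-controlled.
\end{lemma}

\begin{proof}
We use one set $\Omega$ and one number $\gamma=q^{-cr}$ for all $\rho$, where $c>0$ is a small absolute constant. Let $R$ be the set of non-trivial constituents of $\Omega$. By (a) we have $\ell^2=o(r\log q)$, and $\cl(\Gamma)\gamma^{1/a}\leq1$ when $a\leq c/C_0$. So (iii) holds. Condition (ii) is trivial for $g=1$. Fix an absolute constant $r_*\geq8$ so large that (c) applies whenever $r>r_*$.

Suppose that $r\leq r_*$, and let $\Omega$ be the set of cosets of a Borel subgroup. Then $|\Omega|\geq q$. By the Bruhat decomposition, $|R|$ is at most the order of the Weyl group, which is bounded. For $g\neq1$ the group acts non-trivially on $g^\Gamma$, so $|g^\Gamma|\geq q^{c_0r}$ by (a). Then (b) gives $|\chi_\rho(g)|/d_\rho\leq q^{-c_0^3/C_0}$. Thus (i) and (ii) hold if $c$ is small.

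Suppose that $r>r_*$. Then $\Gamma$ is classical, with natural module $\mathbb F_Q^N$, where $Q\in\{q,q^2\}$ and $r<N\leq2r+1$. (In characteristic $2$ we regard odd-dimensional orthogonal groups as symplectic.) Let $\Omega$ be the set of singular one-dimensional subspaces; in the linear and symplectic cases this means all of them. This action is transitive of rank at most $3$, so $|R|\leq2$.

By Warning's second theorem, a quadratic form in $u$ variables over $\mathbb F_q$ has at least $q^{u-2}$ zeros. A Hermitian form in $u$ variables is a quadratic form in $2u$ variables over $\mathbb F_q$. So in every case a subspace of dimension $u\geq3$ contains at least $(Q^{u-2}-1)/(Q-1)\geq Q^{u-3}$ members of $\Omega$. In particular $Q^{N-3}\leq|\Omega|\leq Q^N$, which gives (i).

Let $g\neq1$ and let $x\geq1$ be as in (c). By (a) and (c), $|\chi_\rho(g)|/d_\rho\leq Q^{-c_1x}$ with $c_1=c_0^2/6$. If $x\geq N/2$, this is at most $\gamma$ for $c\leq c_1/2$. If $x<N/2$, the largest eigenspace is unique, so it is Galois invariant and defined over $\mathbb F_Q$. All members of $\Omega$ inside it are fixed by $g$. Therefore $f(g)\geq Q^{-x-3}\geq Q^{-4x}$, and $|\chi_\rho(g)|/d_\rho\leq f(g)^{c_1/4}$. This gives (ii).
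\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}]
By~\eqref{sigma} it is enough to bound $\sigma_k$ by an absolute multiple of $\eps$. Lemmas~\ref{transfer}--\ref{lie} do this for symmetric groups and for groups of Lie type. By the classification of finite simple groups, and since the statement is asymptotic, only the alternating groups remain.

Take an infinite sequence of independent uniform elements of $S_N$. Its even terms are independent and uniform in $A_N$. Let $\rho$ be an irreducible representation of $S_N$ other than the trivial and sign representations. The sum of $\rho$ over the even terms among the first $2k$ is
\[
\tfrac12\big(M_{2k}(\rho)+M_{2k}(\rho\otimes\mathrm{sgn})\big).
\]
By Lemmas~\ref{transfer} and~\ref{sym}, \whp\ this has norm at most $4\eps k$ for all such $\rho$. The number of these even terms is \whp\ within $\eps k$ of $k$. So \whp\ the sum over the first $k$ even terms has norm at most $5\eps k$ for all such $\rho$. Every non-trivial irreducible representation of $A_N$ occurs in the restriction of one of them, and the theorem follows.
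\end{proof}

\section{Concluding remarks and open problems}\label{S:final}

We have seen that a logarithmic number of generators is far more than most Latin squares require. On the other hand, Theorem~\ref{main} gains nothing over~\eqref{old} when $m(L)=1$, as happens for abelian groups. For groups, Corollary~\ref{cayley} tolerates a few small representations. It would be useful to have a parameter which does the same for general Latin squares.

The term $\log\log d$ in Theorem~\ref{one} is necessary by~\cite{LMR}, but we have no matching lower bound in Theorem~\ref{typical} or Theorem~\ref{simple}. In particular, we do not settle the well-known question of whether a bounded number of random elements makes $S_N$ an expander.

Finally, Theorem~\ref{one} requires $k$ of order $\eps^{-2}\log(2/\eps)\log\log d$. We do not know whether the factor $\log(2/\eps)$ can be removed.

\begin{thebibliography}{99}

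\bibitem{AW} R. Ahlswede and A. Winter, Strong converse for identification via quantum channels, \emph{IEEE Trans. Inform. Theory} 48 (2002), 569--579.

\bibitem{AM} J. Allsop and P. Morris, Universal probability bounds for partial Latin squares, arXiv:2606.18174.

\bibitem{AR} N. Alon and Y. Roichman, Random Cayley graphs and expanders, \emph{Random Structures Algorithms} 5 (1994), 271--284.

\bibitem{ABKU} Y. Azar, A. Broder, A. Karlin and E. Upfal, Balanced allocations, \emph{SIAM J. Comput.} 29 (1999), 180--200.

\bibitem{Bha} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{BG} J. Bourgain and A. Gamburd, Uniform expansion bounds for Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$, \emph{Ann. of Math.} 167 (2008), 625--642.

\bibitem{BvH} T. Brailovskaya and R. van Handel, Universality and sharp matrix concentration inequalities, arXiv:2201.05142.

\bibitem{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao, Expansion in finite simple groups of Lie type, \emph{J. Eur. Math. Soc.} 17 (2015), 1367--1434.

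\bibitem{Cas} E. Cassidy, Random permutations acting on $k$-tuples have near-optimal spectral gap and $k=\mathrm{poly}(n)$, preprint, 2024.

\bibitem{CM08} D. Christofides and K. Markstr\"om, Expansion properties of random Cayley graphs and vertex transitive graphs via matrix martingales, \emph{Random Structures Algorithms} 32 (2008), 88--100.

\bibitem{CM} D. Christofides and K. Markstr\"om, Random Latin square graphs, \emph{Random Structures Algorithms} 41 (2012), 47--65.

\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, arXiv:2402.06603.

\bibitem{Gow} W. T. Gowers, Quasirandom groups, \emph{Combin. Probab. Comput.} 17 (2008), 363--387.

\bibitem{Kas} M. Kassabov, Symmetric groups and expander graphs, \emph{Invent. Math.} 170 (2007), 327--354.

\bibitem{KS} M. Kwan and B. Sudakov, Intercalates and discrepancy in random Latin squares, \emph{Random Structures Algorithms} 52 (2018), 181--196.

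\bibitem{LR} Z. Landau and A. Russell, Random Cayley graphs are expanders: a simple proof of the Alon--Roichman theorem, \emph{Electron. J. Combin.} 11 (2004), R62.

\bibitem{LaS} V. Landazuri and G. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974), 418--443.

\bibitem{LT} M. Larsen and P. H. Tiep, Uniform character bounds for finite classical groups, \emph{Ann. of Math.} 200 (2024), 1--70; arXiv:2403.09046.

\bibitem{LP} M. Liebeck and L. Pyber, Upper bounds for the number of conjugacy classes of a finite group, \emph{J. Algebra} 198 (1997), 538--562.

\bibitem{LS} P.-S. Loh and L. Schulman, Improved expansion of random Cayley graphs, \emph{Discrete Math. Theor. Comput. Sci.} 6 (2004), 523--528.

\bibitem{LMR} S. Lovett, C. Moore and A. Russell, Group representations that resist random sampling, arXiv:1405.3636.

\bibitem{Pyb} L. Pyber, Finite groups have many conjugacy classes, \emph{J. London Math. Soc.} 46 (1992), 239--249.

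\bibitem{Roi} Y. Roichman, Upper bound on the characters of the symmetric groups, \emph{Invent. Math.} 125 (1996), 451--485.

\bibitem{Tho} C. J. Thompson, Inequalities and partial orders on matrix spaces, \emph{Indiana Univ. Math. J.} 21 (1971), 469--480.

\end{thebibliography}

\end{document}
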